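# Decay of Spin Correlations in the Higher Spin XXX Chain from Level-$k$ Vertex Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge1$ we prove that the spin correlation of the integrable spin-$k/2$ XXX antiferromagnet is $O\big((\log n)^{1/2}n^{-3/(k+2)}\big)$. The bound holds in the ground states obtained as isotropic limits of traces of level-$k$ vertex operators. The exponent and the power of the logarithm are those predicted by the level-$k$ Wess–Zumino–Witten model. The matching lower bound is not proved.

## 1 Introduction

The spin-$k/2$ XXX chain of Takhtajan and Babujian [1,2] has the Hamiltonian
$$H=\sum_j h_{j,j+1},\qquad h=\sum_{J=1}^k\Big(1+\frac12+\dots+\frac1J\Big)P_J,$$
where $P_J$ projects two neighbouring sites onto total spin $J$. Affleck [3] proposed that its long distance behaviour is that of the $SU(2)$ WZW model at level $k$. With the logarithmic correction of Affleck, Gepner, Schulz and Ziman [4], the prediction is
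$$\langle S^z_0S^z_n\rangle\sim \mathrm{const}\cdot(-1)^n(\log n)^{1/2}\,n^{-3/(k+2)} .\tag{1.1}$$

Konno [5] constructed vertex operators for the level-$k$ Yangian double and proposed using them to compute correlation functions of these chains. The model for this proposal is the treatment of the anisotropic chains by quantum affine algebras [6,7]. Multiple integral formulas and short distance values have since been found [8,9], but they have not yielded large $n$ asymptotics. For spin $1/2$ there is recent rigorous work on the six-vertex scaling limit [10,11] and on polynomial decay in the XXZ chain [12], based on probabilistic representations. For $k\ge2$ we know of no proof of any power law bound.

In this paper we prove the upper bound in (1.1) for all $k$:
$$|\omega(S^z_0S^z_n)|\le C_k(\log n)^{1/2}\,n^{-3/(k+2)}\qquad(n\ge2).$$
Here $\omega$ is any isotropic limit of the vertex operator states of [6], and we show that it is a translation invariant ground state of $H$. We do not prove the lower bound or the uniqueness of the ground state.

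We work with the quantum affine algebra, whose vertex operators are bounded, and make estimates that survive its degeneration to the Yangian double. A correlation at distance $n$ essentially sees only states whose spinon rapidities avoid a window $[-\Lambda,\Lambda]$, with $e^{\pi\Lambda}\approx n$. Inside the window, a product of two spin-$1/2$ vertex operators applied to the vacuum obeys a difference equation that is almost independent of the state. The relevant solutions grow away from the centre. Since the product is bounded at the edges, it is small at the centre. No form factor series is summed, and completeness of spinons is not assumed.

Section 2 collects the facts on vertex operators. Section 3 introduces the transfer matrices and the ground states. Section 4 treats the two-point vectors, and Section 5 the transfer matrices inside a window. Section 6 proves the bound, and Section 7 contains a discussion.

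## 2 Vertex operators

Put
$$r=k+2,\qquad \gamma=\pi/r,\qquad d_a=\sin(a+1)\gamma,\qquad q=-e^{-\eta}.$$
Constants $C,c>0$ depend only on $k$, and $o(1)$ refers to $\eta\to0$.

For $0\le a\le k$, let $\mathcal H_a$ be the irreducible $U_q(\widehat{sl}_2)$-module of highest weight $(k-a)\Lambda_0+a\Lambda_1$, completed in its contravariant form. This form is positive, since it is nondegenerate for $-1<q<0$ and positive near $q=0$. Vectors of the uncompleted module are called *finite*. We call $a$ a *height* and put $\mathcal H=\bigoplus_a\mathcal H_a$.

Let $D$ be the principal degree. By the Weyl–Kac formula, the traces of $e^{-2\eta D}$ on the $\mathcal H_a$ are proportional to $d_a(1+o(1))$. We add constants to $D$ so that these traces equal $d_a$ exactly. The constants agree for $a$ and $k-a$, and their differences are $o(1/\eta)$.

Let $V_l$ be the spin-$l/2$ evaluation module in the principal gradation, with an orthonormal weight basis indexed by $m$. An edge $A=(a\to b)$ is *$l$-admissible* if $a+b+l$ is even and $|a-b|\le l\le\min(a+b,2k-a-b)$. We use three groups of known facts, (V1)–(V3).

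**(V1)** ([13]; [6, §§3.2–3.3].) For a finite dimensional module $V$, an intertwiner from $\mathcal H_a$ to the formal completion of $\mathcal H_b\otimes V$ is determined by its leading term. The possible leading terms are the vectors of weight $a-b$ killed by $e_1^{b+1}$ and $e_0^{k-b+1}$.

For $V=V_l$ there is thus one intertwiner, up to a scalar, for each $l$-admissible edge. We write its components as $\Phi^A_m(u)=\Phi^{ba}_m(u)$, or $\Phi^{(l)}$ when $l$ matters. The spectral parameter is chosen so that $V_l$ is unitary on $\operatorname{Im}u=1/2$ and
$$\Phi(u+v)=e^{i\eta vD}\,\Phi(u)\,e^{-i\eta vD}.\tag{2.1}$$
By self-duality of $V_l$, $\Phi^{ba}_m(u)^\dagger$ is a multiple of $\Phi^{ab}_{-m}(\bar u)$. For $q<0$ the multiple does not depend on $m$.

**(V2)** ([14]; [6, §3, Appendix 1].) Two-point functions solve the $q$-KZ equation of step $ir$. Consequently the matrix elements of $\Phi^{(l)}(u_1)\Phi^{(l')}(u_2)$ between finite vectors converge for $\operatorname{Im}(u_1-u_2)<r-(l+l')/2$. In particular, $\Phi^{(l)}(u)v\in\mathcal H\otimes V_l$ for finite $v$ and $|\operatorname{Im}u|<(r-l)/2$.

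The next lemma is the Hilbert space form of the inversion relations of [13,15].

**Lemma 2.1** *The vertex operators can be normalized so that $\Phi^{ba}_m(u)^\dagger=\Phi^{ab}_{-m}(\bar u)$ and, for real $x$,*
$$\sum_m\Phi^{a'b}_{-m}(x-\tfrac i2)\,\Phi^{ba}_m(x+\tfrac i2)=\delta_{aa'}\,(d_b/d_a)^{1/2},\tag{2.2}$$
$$\sum_a(d_a/d_b)^{1/2}\,\Phi^{ba}_m(x+\tfrac i2)\,\Phi^{ab}_{-m'}(x-\tfrac i2)=\delta_{mm'}.\tag{2.3}$$
*They then satisfy $\|\Phi(u)\|\le C$ for $|\operatorname{Im}u|\le1/2$.*

*Proof.* By (V2) and Schur's lemma, suitable multiples $I^{ba}$ of $\Phi^{ba}(i/2)$ are isometries into $\mathcal H_b\otimes V_l$ with orthogonal ranges.

We show that the ranges fill the space. A bounded operator on $\mathcal H_b\otimes V_l$ commuting with the algebra gives an intertwiner into $\mathcal H_b\otimes V_l\otimes V_l^*$. By (V1) its leading term is a diagonal matrix. This matrix is a polynomial of degree at most $b$ in one of $q^{\pm2m}$, and of degree at most $k-b$ in the other. Such matrices form a space of dimension $\min(b,l)+\min(k-b,l)+1-l$, which is the number of admissible $a$. So the range projections span all such operators, including the identity.

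Write $(I^{ba}_m)^\dagger=\kappa\, e^{\eta D}I^{ab}_{-m}e^{-\eta D}$. Taking the trace of $e^{-2\eta D}(I^{ba})^\dagger I^{ba}$ gives $d_a=|\kappa|^2d_b$. Hence $\Phi^{ba}(i/2)=(d_b/d_a)^{1/4}I^{ba}$, with suitable phases, has the stated properties. The norm bound follows from the three lines theorem. ∎

**(V3)** ([14]; [6, §§3–4]; [15, §1.5, Appendix 2].) For real $u=u_1-u_2$, the product $\Phi^{(l')}(u_2)\Phi^{(l)}(u_1)$ is obtained from $\Phi^{(l)}(u_1)\Phi^{(l')}(u_2)$ by applying the $R$-matrix $\check R(u)$ to the spins and a matrix to the intermediate height. Both matrices are unitary, by Lemma 2.1. We need the following details.

(a) If $l=k$, the second matrix is a scalar. For $l'\in\{1,k\}$ it is, up to a phase and a bounded power of $e^{i\eta u}$, the standard ratio of four infinite products (see [16, §2.1]). This scalar and $\check R(u)$ are holomorphic and bounded by $C$ for $|\operatorname{Im}u|\le1/4$. For $l'=k$ the scalar is independent of the heights.

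(b) Let $l=l'=k$. Up to conjugation by diagonal sign matrices, depending only on the parity of the site,
$$\check R(u)\longrightarrow\sum_{J=0}^k\ \prod_{p=J+1}^k\frac{ip-u}{ip+u}\,P_J=1-2iu\,(h-\mathrm{const})+O(u^2).$$

(c) Let $l=l'=1$. The combination $\sum_m m\,\Phi_m(u_1)\Phi_{-m}(u_2)$ is exchanged into itself by a unitary matrix $S(u)$ on two-step paths, made of elliptic RSOS weights. As $\eta\to0$ the theta quotients become sine quotients, and locally uniformly in $|\operatorname{Im}u|\le1/4$,
$$S(u)\longrightarrow\rho(u)\big(1+(\beta(u)-1)\Pi\big),\qquad \beta(u)=\frac{\sinh\gamma(i+u)}{\sinh\gamma(i-u)},\tag{2.4}$$
$$\rho(u)=\exp\Big(-i\int_0^\infty g(p)\,\frac{\sin pu}{p}\,dp\Big),\qquad g(p)=\frac{2\tanh(p/2)}{e^{rp}-1}.$$
On the paths $a\to b\to a$ with given $a$, $\Pi$ is the orthogonal projection onto the vector $(\sqrt{d_b})_b$. It vanishes on paths with distinct ends. The signs of the off-diagonal weights are fixed by (2.3).

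## 3 Transfer matrices and ground states

Let $\mathcal F$ be the space of Hilbert–Schmidt operators on $\mathcal H$, and let $\mathcal F_0$ be the subspace of those preserving each $\mathcal H_a$. We call $f\in\mathcal F$ *finite* if it is a finite sum of operators $|v\rangle\langle v'|$ with $v,v'$ finite.

**Definition 3.1** For $l$-admissible edges $A,B$ put
$$T^{(l)}_{AB}(u)f=\sum_m\Phi^A_m(u)\,f\,\Phi^B_m(\bar u)^\dagger .$$
We write $T(u)=\sum_{A,B}T^{(k)}_{AB}(u)$ and $t_{AB}=T^{(1)}_{AB}$. On $\mathcal F_0$ we put $t(u)=\sum_At_{AA}(u)$.

These operators are bounded for $|\operatorname{Im}u|\le1/2$. In this strip $T(u)$ and the diagonal blocks $T^{(l)}_{AA}(u)$ are contractions, and $T(u)^\dagger=T(\bar u)$, $t(u)^\dagger=t(\bar u)$. For real $x$, the operators $T(x\pm i/2)$ are mutually inverse unitaries. By (V3) the $T(u)$ commute with each other and with $t(v)$. For finite $f$, (V2) shows that $T^{(l)}_{AB}(u)f$ is holomorphic for $|\operatorname{Im}u|<(r-l)/2$.

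Put $\Omega_a=d_a^{-1/2}e^{-\eta D}|_{\mathcal H_a}$, and let $\Omega$ be the unit vector proportional to $\sum_a d_a\Omega_a$. By (2.1) and (2.2),
$$T^{(l)}_{AA}(u)\,\Omega_a=\Omega_b\quad\text{for }A=(a\to b),\qquad T(u)\Omega=\Omega,\qquad t(u)\Omega=2\cos\gamma\;\Omega.\tag{3.1}$$

**Lemma 3.1** *Almost every point $\tau(u)$ of the joint spectrum of the $T(u)$ satisfies*
$$|\tau(u)|=\prod_{\xi\in X}\Big|\tanh\frac{\pi(u-\xi)}2\Big|\qquad(|\operatorname{Im}u|<1)$$
*for a locally finite periodic multiset $X\subset\mathbf R$. The spectral projections $E(\mathcal S)$ onto Borel sets $\mathcal S$ of such $X$ commute with all blocks $T^{(l)}_{AB}(u)$.*

*Proof.* For finite $f$, the vector $T(u)f$ is holomorphic in $|\operatorname{Im}u|<1$. Cauchy estimates, integrated against the spectral measure of $f$, show that almost every $\tau$ extends to this strip.

The function $\tau$ has period $2\pi/\eta$, is unimodular on $\operatorname{Im}u=\pm1/2$, and satisfies $\tau(u+i/2)\tau(u-i/2)=1$. So its zeros are real, and it is a Blaschke product on the strip $|\operatorname{Im}u|<1/2$.

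For real $x,v$ and $P=T(x)^2$, (V3a) gives $PT^{(l)}_{AB}(v)=\lambda T^{(l)}_{AB}(v)P$ with $|\lambda|=1$. By the Fuglede–Putnam theorem $P^2$, and hence $P$, commutes with the block. Finally, $X$ is determined by $\tau^2$. ∎

The points of $X$ play the role of the spinon rapidities of [6,17].

**Lemma 3.2** *Let $A,B$ be $1$-admissible edges, continued by $l$-admissible edges $A',B'$. Suppose that both composite edges $A'',B''$ are admissible for the same one, $l'$, of the numbers $l\pm1$, and not for the other. Let $f$ be finite, $|\operatorname{Im}u|\le\frac12$ and $|\operatorname{Im}u\pm\frac{l+1}2|<\frac{k+1}2$. Then*
$$T^{(l)}_{A'B'}(u)\;t_{AB}\big(u\pm i\tfrac{l+1}2\big)f=C^\pm\,T^{(l')}_{A''B''}\big(u\pm i\tfrac{l'-l}2\big)f .\tag{3.2}$$
*For diagonal blocks $C^\pm=1$. For $l=k$ we have $|C^\pm|=1+o(1)$ and $C^+/C^-=1+o(1)$.*

*Proof.* At these spectral parameters $V_l\otimes V_1$ has the composition factors $V_{l\pm1}$. For one sign $V_{l'}$ is a submodule, with an embedding $\iota$. The product of the two vertex operators is then $\alpha_A\,\iota\,\Phi^{(l')}$, because the other factor admits no intertwiner. For the other sign $V_{l'}$ is a quotient, and $\iota^\dagger$ maps the product to $\alpha'_A\Phi^{(l')}$.

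The two sides of $f$ carry conjugate parameters, so each case occurs once. This gives (3.2), the two constants being $\alpha_A\bar\alpha'_B$ and $\alpha'_A\bar\alpha_B$. Pairing with the vectors $\Omega_a$ and using (3.1) gives $\alpha_A\bar\alpha'_A=1$.

For $l=k$ it remains to see that $\alpha_A/\alpha'_A$ is independent of $A$ up to a factor $1+o(1)$. By the diagram automorphism we may take $A=(a\to a+1)$. In the homogeneous gradation, (V1) forces the leading term of the product to be a scalar function times a fixed vector in the spin-$\frac{k-1}2$ component of $V_k\otimes V_1$. On this component $\check R$ acts by a scalar that does not depend on the weight. The $q$-KZ equation therefore shows that the scalar function is independent of $a$, up to a constant. The ratio $\alpha_A/\alpha'_A$ is the ratio of its values at two fixed points, up to factors $1+o(1)$ from the change of gradation. ∎

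Let $I(x)=\Phi^{(k)}(x+i/2)$. It is a unitary $\mathcal H\to\mathcal H\otimes V_k$ for real $x$. For $Y\in\operatorname{End}V_k$ put $\Theta_Y(x)=I(x)^\dagger(1\otimes Y)I(x)$.

**Lemma 3.3** *$\Theta_Y$ extends holomorphically to $|\operatorname{Im}x|<c$, with norm at most $C\|Y\|$.*

*Proof.* Choose a basis $Y_\alpha$ of $\operatorname{End}V_k$ and write
$$\check R(x)^{-1}(1\otimes Y)\check R(x)=1\otimes Y+\sum_\alpha Y_\alpha\otimes c_\alpha(Y,x),\qquad c_\alpha=O(x).$$
Exchanging $I(0)$ and $I(x)$ gives
$$\Theta_Y(x)=\Theta_Y(0)+\sum_\alpha I(0)^\dagger\big(\Theta_{Y_\alpha}(x)\otimes c_\alpha(Y,x)\big)I(0).$$
For $|x|<c$ this linear system is solved by a Neumann series. Now translate by (2.1). ∎

Iterating $I(0)$ lets the local observables $y$ of the sites $1,2,\dots$ act on $\mathcal H$. Put $\omega_\eta(y)=\langle\Omega,y\Omega\rangle$. If $\theta$ is the shift, then $T(-i/2)\,y\Omega=\theta(y)\Omega$. So $\omega_\eta$ extends to a translation invariant state of the infinite chain.

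**Definition 3.2** A *vertex operator state* is a weak-$*$ limit point of $\omega_\eta$ as $\eta\to0$, conjugated by the sign matrices of (V3b).

Such states exist by compactness. The conjugation does not affect $S^z$.

**Proposition 3.1** *Every vertex operator state $\omega$ is a translation invariant ground state of $H$. That is, $\omega(y^\dagger[H,y])\ge0$ for all local $y$.*

*Proof.* Translation invariance survives the conjugation because $\omega_\eta$ is invariant under rotations about the $z$-axis.

Let $y$ be supported away from site 1. Move $I(w)$ through the support of $y$ by (V3), and use Lemma 3.3. This gives
$$T(-\tfrac i2+w)\,y\Omega=\big(\theta(y)+2iw\,[H_\eta,\theta(y)]+O(w^2)\big)\Omega,$$
where the density of $H_\eta$ is defined by $\check R'(0)$ and tends to $h$ by (V3b). The left side has norm $\|y\Omega\|$ for real $w$, and at most this norm for small $w\in i\mathbf R_{>0}$. Hence $\omega_\eta(y^\dagger[H_\eta,y])\ge0$. Let $\eta\to0$. ∎

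For $l\in\{1,k\}$ define
$$\sigma_l(u)=\sum_A\sum_m m\,\Phi^A_m(u)\,\Omega\,\Phi^A_m(\bar u)^\dagger\in\mathcal F_0,$$
where $A$ runs over the $l$-admissible edges.

**Proposition 3.2** *For $n\ge1$ and real $x$,*
$$\omega_\eta(S^z_0S^z_n)=-\langle\sigma_k(0),\,T(0)^{n-1}\sigma_k(0)\rangle,\tag{3.3}$$
$$(t(0)-2\cos\gamma)\,\sigma_k(0)=(T(0)-1)\,\sigma_1(0),\tag{3.4}$$
$$T(x-\tfrac i2)\,\sigma_k(x+\tfrac i2)=-\sigma_k(x-\tfrac i2).\tag{3.5}$$

*Proof.* Let $\dot T(u)$ be $T(u)$ with a factor $m$ inserted in the sum. Then $\dot T(u)^\dagger=-\dot T(\bar u)$ and $\dot T(u)\Omega=\sigma_k(u)$. The function $\langle\Omega,\dot T(u)T(u)^{n-1}\dot T(u)\Omega\rangle$ is holomorphic and, by (2.1), invariant under real translations. So it is constant. Its values at $-i/2$ and $0$ are the two sides of (3.3).

Since $\check R$ preserves the total weight, $T$ and $t$ still commute when $e^{i\alpha m}$ is inserted in both. Differentiating at $\alpha=0$ and applying the result to $\Omega$ gives (3.4). Equation (3.5) follows from (2.1) and (2.3). ∎

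## 4 Two-point vectors

Fix $l\in\{1,k\}$. Let $\mathcal P$ be the space of families $f^{cba}$ of Hilbert–Schmidt operators $\mathcal H_a\to\mathcal H_c$, indexed by $l$-admissible paths $a\to b\to c$. Its squared norm is $\sum(d_c/d_a)^{1/2}\|f^{cba}\|^2$. Define
$$(U(u)f)^{cba}=\sum_eT^{(l)}_{(b\to c),(e\to a)}(u)\,f^{bae}.$$
On $\operatorname{Im}u=-1/2$ this operator is unitary. Indeed, by Lemma 2.1 it is then the canonical map $\operatorname{Hom}(\mathcal H_a\otimes V_l,\mathcal H_b)\to\operatorname{Hom}(\mathcal H_a,\mathcal H_b\otimes V_l)$, the factors $d^{1/4}$ being absorbed by the norm.

**Definition 4.1** For $-\frac12\le\operatorname{Im}u_1\le\operatorname{Im}u_2\le\frac32$ put
$$G_{mm'}(u_1,u_2)^{cba}=\Phi^{cb}_m(u_1)\,\Phi^{ba}_{m'}(u_2)\,\Omega .$$

If $u_j=x_j+i(2s_j-\frac12)$, then up to the weights in $\Omega$ this means
$$e^{-\eta s_1D}\,\Phi\big(x_1+i(s_1-\tfrac12)\big)\,e^{-\eta(s_2-s_1)D}\,\Phi\big(x_2+i(s_2-\tfrac12)\big)\,e^{-\eta(1-s_2)D}.$$
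By Hölder's inequality $G_{mm'}$ is bounded by $C$, continuous on this tube and holomorphic inside it. Inserting (2.3) on its right and using (2.1) gives the cyclicity relation (compare [18])
$$G_{mm'}(u_1,u_2)=U(u_1)\,G_{m'm}(u_2,u_1+2i)\qquad(\operatorname{Im}u_1=-\tfrac12).\tag{4.1}$$

We call the components of these vectors, for $l=1$ or $k$, *two-point vectors*. For $|\operatorname{Im}u|\le1/2$, the vector $\sigma_l(u)$ is a combination of two-point vectors taken at $(u,u+i)$.

**Lemma 4.1** *Let $N_y$ be the number of points of $X$ in $[y,y+1]$. Then $\|e^{cN_y}Y\|\le C$ for all real $y$ and all two-point vectors $Y$.*

*Proof.* The base of the tube is a triangle. Its three vertices are related by (4.1), and $U$ commutes with $N_y$. By the maximum principle we may therefore assume $\operatorname{Im}u_1=\operatorname{Im}u_2=-1/2$.

Let $\operatorname{Im}w=-1/2$. In $T(w)Y$, move the left factor $\Phi^{(k)}(w)$ through $\Phi(u_1)\Phi(u_2)$ by (V3a). The result is a finite sum of vectors $\Phi(u_1)\Phi(u_2)\,\Theta_{Y'}(w+i/2)\,\Omega$, with coefficients that are holomorphic and bounded near that line.

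By Lemma 3.3, $T(w)Y$ continues to $\operatorname{Im}w=-\frac12-c'$ with norm at most $C$, for some constant $c'\in(0,1/4)$. On this line every factor in Lemma 3.1 is at least 1. Hence $|\tau(y-\frac i2-ic')|\ge e^{cN_y}$, and the spectral theorem gives the claim. ∎

From now on $\mathcal P$ and $U$ refer to $l=1$, and $G=\sum_m m\,G_{m,-m}$. Define an isometry $J:\mathcal F_0\to\mathcal P$ by
$$(Jf)^{aba}=\Big(\frac{d_b}{2d_a\cos\gamma}\Big)^{1/2}f_a,$$
the other components being zero. The definitions give
$$JJ^\dagger=\Pi,\qquad J^\dagger U(u)J=\frac{t(u)}{2\cos\gamma},\qquad \sigma_1(0)=\sqrt{2\cos\gamma}\;J^\dagger G(0,i).\tag{4.2}$$

## 5 Windows without spinons

Put $c_1=2\pi/(k+1)$, so that $2\gamma<c_1\le\pi$. Define
$$\mathcal S_\Lambda=\Big\{X:\ \sum_{\xi\in X}e^{-c_1(|\xi|-\Lambda-3)}\le1\Big\}.$$
Fix $L$, and let $\Lambda_0\le\Lambda\le L$, where $\Lambda_0$ is a large constant. We take $\eta$ so small that the $o(1)$ errors in Lemma 3.2, and in (2.4) for $|\operatorname{Re}u|\le2L+4$, are below $e^{-2\gamma L}/L$.

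Let $\mathcal S\subset\mathcal S_\Lambda$ be a Borel set and $E=E(\mathcal S)$. All operators in this section are restricted to the range of $E$. We write
$$\varepsilon(x)=e^{-2\gamma(\Lambda-|x|)},\qquad\varepsilon_0=\varepsilon(0).$$
Let $\chi=\pm1$ be the sign of $T(0)$. By Lemma 3.1,
$$T(u)=\chi+O\big(e^{-c_1(\Lambda-|\operatorname{Re}u|)}\big)\qquad\big(|\operatorname{Re}u|\le\Lambda+2,\ |\operatorname{Im}u|\le\tfrac12\big).\tag{5.1}$$

**Proposition 5.1** *The blocks $t_{AB}(u)$ continue holomorphically to $|\operatorname{Re}u|\le\Lambda+1$, $|\operatorname{Im}u|\le\frac{k+1}2$. On this set*
$$\|t_{AB}(u)-t_{AB}(0)\|\le C\varepsilon(\operatorname{Re}u).$$

*Proof.* Let $f$ be finite. By monotone convergence we may assume that the number of points of $X$ per period is bounded on $\mathcal S$. Lemma 3.2 with $l=k$ continues $t_{AB}(w)f$ up to $\operatorname{Im}w=r/2$ by the formula
$$t_{AB}(w)f=C^+\,T\big(w-i\tfrac{k+1}2\big)^{-1}\,T^{(k-1)}_{A''B''}\big(w-i\tfrac r2\big)f .$$
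The only poles in the strip $\frac12\le\operatorname{Im}w\le\frac r2$ are at $X+i\frac{k+1}2$.

Let $b_X(w)$ be the Blaschke product of this strip with these zeros. Then $b_X(w)\,E\,t_{AB}(w)f$ is holomorphic, and its norm is periodic in $\operatorname{Re}w$. On both boundary lines its norm is at most $C\|Ef\|$, so the same bound holds inside.

The strip has width $(k+1)/2$. So for $|\operatorname{Re}w|\le\Lambda+2$,
$$|b_X(w)|\ge\exp\Big(-C\sum_{\xi\in X}e^{-c_1|\xi-\operatorname{Re}w|}\Big)\ge c .$$
The lower half plane is treated in the same way. Thus $\|t_{AB}(w)\|\le C$ on the rectangle $|\operatorname{Re}w|\le\Lambda+2$, $|\operatorname{Im}w|\le r/2$.

Comparing the two signs in (3.2) gives
$$t_{AB}(x+\tfrac{ir}2)=(C^+/C^-)\,T(x-\tfrac i2)^2\,t_{AB}(x-\tfrac{ir}2).$$
By (5.1), the two boundary values differ by $O(e^{-c_1(\Lambda-|x|)})+O(e^{-2\gamma L}/L)$.

Apply Cauchy's formula on the rectangle with the kernel $\gamma\coth\gamma(w-u)-\gamma\coth\gamma w$. This kernel has period $ir$, and on the boundary it is at most $C\min(1,e^{-2\gamma(|\operatorname{Re}w|-|\operatorname{Re}u|)})$. The vertical sides contribute $O(\varepsilon(\operatorname{Re}u))$. So do the horizontal sides, because $c_1>2\gamma$. ∎

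**Proposition 5.2** *The spectrum of $t(0)$ lies within $C\varepsilon_0$ of $\{2\cos j\gamma:1\le j\le k+1\}$. On the spectral subspace belonging to $j=1$ we have $\chi=+1$.*

*Proof.* For the first claim we use the annular Temperley–Lieb calculus (see [19]). For $n$-step paths $p,p'$ with common endpoints, let $t_{p,p'}$ be the product of the blocks $t_{AB}(0)$ along them. For a Temperley–Lieb element $Z$ acting on paths, put $\operatorname{cl}Z=\sum Z_{p,p'}\,t_{p,p'}$.

Sum $t_{A'B'}(\mp\frac i2)\,t_{AB}(\pm\frac i2)$ over a turn $b\to b'\to b$ of one path, with weight $(d_{b'}/d_b)^{1/2}$. By (2.2) and (2.3), with the appropriate choice of sign, the result is the corresponding weight for a turn of the other path. By Proposition 5.1 the same holds for the blocks at $0$, up to $O(\varepsilon_0)$.

So caps can be moved from $p'$ to $p$, just as when a diagram is closed in an annulus. Up to $O(\varepsilon_0)$, the closure of a diagram is therefore a product with one factor $2\cos\gamma$ for each contractible loop and one factor $t(0)$ for each other loop.

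The Jones–Wenzl projection on $k+1$ strands acts as zero on paths. Its annular closure is the Chebyshev polynomial with the simple roots $2\cos j\gamma$. Since $t(0)$ is self-adjoint, the first claim follows.

Now let $\psi=(\psi_a)$ be a unit vector in the subspace $j=1$. Write $t_a=t_{AA}(0)$ for $A=(a\to a+1)$. The $t_a$ are contractions, so
$$2\cos\gamma-C\varepsilon_0\le2\sum_a\operatorname{Re}\langle\psi_{a+1},t_a\psi_a\rangle\le2\sum_a\|\psi_a\|\,\|\psi_{a+1}\|\le2\cos\gamma .$$
Up to $O(\varepsilon_0^{1/2})$, it follows that $\|\psi_a\|$ is proportional to $d_a$ and that $t_a\psi_a=(d_a/d_{a+1})\psi_{a+1}$. Hence $t_{k-1}\cdots t_0\psi_0=\psi_k+O(\varepsilon_0^{1/2})$.

For the diagonal blocks of the increasing edges $a\to a+l$, Lemma 3.2 gives
$$T^{(l+1)}(0)=T^{(l)}(-\tfrac i2)\,t(\tfrac{il}2),\qquad T^{(l+1)}(-\tfrac i2)=T^{(l)}(0)\,t\big(-\tfrac{i(l+1)}2\big).$$
By induction and Proposition 5.1, $T(0)\psi_0=t_{k-1}\cdots t_0\psi_0+O(\varepsilon_0)$. If $\chi\psi=-\psi$, then (5.1) gives $T(0)\psi_0=-\psi_k+O(\varepsilon_0)$. This is impossible for large $\Lambda_0$. Since $\chi$ commutes with $t(0)$, the second claim follows. ∎

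## 6 Correlation functions

Let $\mathcal R$ be the rectangle $|\operatorname{Re}w|\le\Lambda$, $-1\le\operatorname{Im}w\le0$. We first treat a model problem.

**Lemma 6.1** *Let $\Pi_0,\Pi_1$ be orthogonal projections of rank one in $\mathbf C^2$ with $\operatorname{tr}\Pi_0\Pi_1=\cos^2j\gamma/\cos^2\gamma$, where $2\le j\le k$. Alternatively, let $\Pi_0=\Pi_1=1$ in $\mathbf C$. Put $W_\nu(w)=1+(\beta(2w)-1)\Pi_\nu$ for $\nu=0,1$.*

*Let $\varphi$ be holomorphic on $\mathcal R$, with values in this space tensored with a Hilbert space. Define*
$$e_0(x)=\varphi(-x)-W_0(x)\varphi(x),\qquad e_1(x)=\varphi(x-i)-W_1(x)\varphi(-x-i).$$
*Then*
$$\|\varphi(-\tfrac i2)\|\le Ce^{-\gamma\Lambda}\max_{\mathcal R}\|\varphi\|+C\int_{-\Lambda}^\Lambda e^{-\gamma|x|}\big(\|e_0(x)\|+\|e_1(x)\|\big)\,dx .$$

*Proof.* The map $z=\cosh\pi w$ glues the strip $-1\le\operatorname{Im}w\le0$ into the plane, identifying $x$ with $-x$ on each edge. Since $W_\nu(0)=1$ and $W_\nu(w)W_\nu(-w)=1$, the conditions $e_0=e_1=0$ define a holomorphic vector bundle $\mathcal E$ on this plane.

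The norm of a section is subharmonic. Indeed, $|\beta(2w)|\ge1$ just above the real axis and $|\beta(2w)|\le1$ just below it. So near a seam the norm is the maximum of the norms of the two analytic continuations.

For large $\operatorname{Re}w$, sections are solutions of $\varphi(w-i)=M(w)\varphi(w+i)$, where $M(w)=W_1(w)W_0(w+i)$. Since $\beta(+\infty)=-e^{2i\gamma}$, we have $M(w)=M_\infty+O(e^{-4\gamma\operatorname{Re}w})$ with $M_\infty$ unitary. In rank two,
$$\det M_\infty=e^{4i\gamma},\qquad\operatorname{tr}M_\infty=2e^{2i\gamma}\cos2j\gamma .$$
In rank one, $M_\infty=e^{4i\gamma}$.

The perturbation decays exponentially. A Neumann series for the jump problem on a far half-cylinder therefore gives a frame of the form $e^{\mu w}(v_\mu+o(1))$, where $M_\infty v_\mu=e^{-2i\mu}v_\mu$. Choose the exponents in $(-\pi,0)$. Then
$$\mu+\pi\in\{(j-1)\gamma,\ \pi-(j+1)\gamma\}\quad\text{in rank two},\qquad \mu+\pi=\pi-2\gamma\quad\text{in rank one}.$$
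In every case $\mu+\pi\ge\gamma$.

Extend $\mathcal E$ to $\mathbf P^1$ by this frame. A global section has a subharmonic norm tending to zero, so it vanishes. By Serre duality, $H^1(\mathcal E^*\otimes K_{\mathbf P^1})=0$. Hence there is an $\mathcal E^*$-valued form $K(w)\,dw$ whose only singularity is a simple pole at $w=-i/2$, with any prescribed residue. Regularity at infinity gives $\|K(w)\|\le Ce^{-\gamma|\operatorname{Re}w|}$.

Integrate $K\varphi$ around $\mathcal R$. On each horizontal side, the contributions of $x$ and $-x$ cancel except for $e_0$ and $e_1$. ∎

For a Borel set $\mathcal S$, let $\mathcal N(\mathcal S)$ be the supremum of $\|E(\mathcal S)Y\|$ over all two-point vectors $Y$.

**Proposition 6.1** *In the setting of Section 5,*
$$\|E\sigma_k(0)\|\le C\,\Lambda^{1/4}e^{-3\gamma\Lambda/2}\,\mathcal N(\mathcal S).$$

*Proof.* **Step 1: the part $\chi=+1$.** On this part, (3.5) and (5.1) show that $\sigma_k$ is antiperiodic under $u\to u+i$, up to an error $O(e^{-c_1(\Lambda-|x|)})\,\mathcal N(\mathcal S)$. Apply Cauchy's formula with kernel $\pi/\sinh\pi u$ on $|\operatorname{Re}u|\le\Lambda$, $|\operatorname{Im}u|\le1/2$. It bounds this part of $\sigma_k(0)$ by $C\Lambda e^{-c_1\Lambda}\mathcal N(\mathcal S)$, which suffices.

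Let $Q_j$ be the spectral projections of Proposition 5.2. On $\chi=-1$, the operator $t(0)-2\cos\gamma$ has an inverse of norm at most $C$. By (3.4) and (4.2), it remains to bound $Q_jJ^\dagger EG(0,i)$ for $2\le j\le k+1$.

**Step 2: the scalar factor.** As in the construction of minimal form factors [20], put
$$F(u)=\exp\int_0^\infty g(p)\,\frac{1-\cos p(u+i)}{2p\sinh p}\,dp .$$
Then $F(-u)=\rho(u)F(u)$, $F(-2i-u)=F(u)$ and $F(-i)=1$. Since $g(p)=1/r-p/2+O(p^2)$,
$$|F(u)|\asymp(1+|\operatorname{Re}u|)^{-1/4}\,e^{\gamma|\operatorname{Re}u|/4}\qquad(-2\le\operatorname{Im}u\le0).\tag{6.1}$$
For $w\in\mathcal R$ set
$$\varphi(w)=\frac{E\,G(\frac i2+w,\frac i2-w)}{F(2w)},$$
so that $\varphi(-i/2)=EG(0,i)$. The exchange relation and (4.1) give
$$\varphi(-x)=\mathcal W_0(x)\varphi(x),\qquad\varphi(x-i)=\mathcal W_1(x)\varphi(-x-i),\tag{6.2}$$
where
$$\mathcal W_0(x)=\frac{S(2x)}{\rho(2x)},\qquad\mathcal W_1(x)=U(x-\tfrac i2)\,\mathcal W_0(x)\,U(-x-\tfrac i2)^{-1}.$$

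Put $J'=U(-i/2)J$, $\Pi_0=JJ^\dagger$ and $\Pi_1=J'J'^\dagger$. The operators $\mathcal W_\nu(x)$ are unitary for real $x$. By (2.4) and Proposition 5.1, in a complex neighbourhood of $[-\Lambda,\Lambda]$ of fixed width,
$$\mathcal W_\nu(w)=1+(\beta(2w)-1)\Pi_\nu+O(\varepsilon(\operatorname{Re}w)).\tag{6.3}$$
In particular, (6.2) continues $\varphi$ across the horizontal sides of $\mathcal R$.

**Step 3: a maximum principle.** We claim that
$$\mathcal M:=\max_{\mathcal R}\|\varphi\|\le C\Lambda^{1/4}e^{-\gamma\Lambda/2}\,\mathcal N(\mathcal S).\tag{6.4}$$
On the vertical sides this bound is (6.1).

On a horizontal side, $\log\|\varphi\|$ takes equal values at $x$ and $-x$. Differentiating (6.2) shows that the sum of its outward normal derivatives at these two points is minus the expectation of $i\mathcal W_\nu^{-1}\mathcal W_\nu'$ in a unit vector. We have $i\beta'/\beta\ge0$ on the real axis. So by (6.3) this sum is at most $C\varepsilon(x)$.

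Add to $\log\|\varphi\|$ the harmonic function
$$C'e^{-2\gamma\Lambda}\cosh(2\gamma x)\cos\big(2\gamma(y+\tfrac12)\big),\qquad w=x+iy .$$
It lies between $0$ and $C'$, and its outward derivative on the horizontal sides is at most $-cC'\varepsilon(x)$. For $C'$ large, the resulting subharmonic function cannot attain its maximum in the interior of a horizontal side. This proves (6.4).

**Step 4: reduction to the model problem.** Put $s=\cos j\gamma/\cos\gamma$ and
$$\varphi_0=Q_jJ^\dagger\varphi,\qquad\varphi_1=Q_jJ'^\dagger\varphi .$$
By (4.2) and Propositions 5.1 and 5.2, both $Q_jJ^\dagger J'$ and $Q_jJ'^\dagger J$ equal $sQ_j+O(\varepsilon_0)$. So, up to $O(\varepsilon(x)\mathcal M)$, the first relation in (6.2) gives
$$\varphi_0(-x)=\beta(2x)\varphi_0(x),\qquad\varphi_1(-x)=\varphi_1(x)+(\beta(2x)-1)\,s\,\varphi_0(x).$$
The second relation gives the analogous equations on the lower side, with $\varphi_0$ and $\varphi_1$ interchanged.

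If $2\le j\le k$, then $|s|<1$. Choose unit vectors in $\mathbf C^2$ with inner product $s$, and regard $\varphi_0,\varphi_1$ as the inner products of a single function with them. This function satisfies the rank two problem of Lemma 6.1, with errors $O(\varepsilon(x)\mathcal M)$.

If $j=k+1$, then $s=-1$ and $\|(J+J')Q_j\|^2=O(\varepsilon_0)$. Hence $\varphi_0+\varphi_1=O(e^{-\gamma\Lambda}\mathcal M)$. So $\varphi_0$ satisfies the rank one problem, with errors $O((\varepsilon(x)+e^{-\gamma\Lambda})\mathcal M)$.

In both cases Lemma 6.1 gives $\|\varphi_0(-i/2)\|\le Ce^{-\gamma\Lambda}\mathcal M$. Together with (6.4), this finishes the proof. ∎

**Theorem 6.1** *For every $k\ge1$ there is a constant $C_k$ such that every vertex operator state $\omega$ of the spin-$k/2$ XXX chain satisfies*
$$|\omega(S^z_0S^z_n)|\le C_k\,\frac{(\log n)^{1/2}}{n^{3/(k+2)}}\qquad(n\ge2).$$

*Proof.* Let $L=\lfloor(\log n)/\pi\rfloor$. We may assume $L>\Lambda_0$. Take $\eta$ small as in Section 5. By (3.3) we must bound $\int|\tau(0)|^{n-1}d\mu$, where $\mu$ is the spectral measure of $\sigma_k(0)$.

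Let $\Lambda(X)$ be the largest integer $\Lambda\in[\Lambda_0,L]$ with $X\in\mathcal S_\Lambda$. If there is none, put $\Lambda(X)=\Lambda_0$. For every Borel set $\mathcal S\subset\{\Lambda(X)=\Lambda\}$,
$$\mu(\mathcal S)\le C\Lambda^{1/2}e^{-3\gamma\Lambda}\,\mathcal N(\mathcal S)^2 .$$
For $\Lambda>\Lambda_0$ this is Proposition 6.1. For $\Lambda=\Lambda_0$ it holds because $\sigma_k(0)$ is a combination of two-point vectors. In particular, the set $\Lambda(X)=L$ contributes at most $CL^{1/2}e^{-3\gamma L}$.

Now let $\Lambda=L-p$ with $p\ge1$, and put $R=\Lambda+p/2$. We split the set $\Lambda(X)=\Lambda$ into two parts.

On the first part, $X$ meets $[-R,R]$. There Lemma 3.1 gives $|\tau(0)|\le1-e^{-\pi R}$, so $|\tau(0)|^{n-1}\le\exp(-ce^{\pi p/2})$.

On the second part $\mathcal S'$, all $\xi\in X$ have $|\xi|>R$. Since $X\notin\mathcal S_{\Lambda+1}$,
$$Z:=\sum_{|\xi|>R}e^{-c_1(|\xi|-R)}\ge c\,e^{c_1p/2}.$$
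By Lemma 4.1 and Minkowski's inequality, each moment of $Z$ in a two-point vector is bounded, uniformly in $R$ and $\eta$. Chebyshev's inequality gives $\mathcal N(\mathcal S')^2\le Ce^{-4\gamma p}$.

Summing over $p$,
$$|\omega_\eta(S^z_0S^z_n)|\le CL^{1/2}e^{-3\gamma L}\sum_{p\ge0}e^{3\gamma p}\Big(e^{-ce^{\pi p/2}}+e^{-4\gamma p}\Big)\le CL^{1/2}e^{-3\gamma L}.$$
The constant does not depend on $n$ or $\eta$, and $e^{-3\gamma L}\asymp n^{-3/r}$. Let $\eta\to0$ at fixed $n$. ∎

*Remark.* The exponent has two sources. The scalar factor $F$ contributes $(\log n)^{1/2}n^{-1/(k+2)}$. The value $j=2$ in Lemma 6.1, which labels the spin-$1/2$ primary field, contributes $n^{-2/(k+2)}$.

## 7 Discussion

We have obtained the upper bound in (1.1), with the predicted exponent and logarithm, for every spin. In particular the vertex operator states have no Néel order along the $z$-axis, and for spin 1 their correlation is $O((\log n)^{1/2}n^{-3/4})$.

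Two problems remain. The first is the lower bound. It amounts to showing that the slowest growing solution in Lemma 6.1 occurs in $G$ with a coefficient bounded away from zero. We expect this to follow from the two-spinon contribution to (3.3), which requires a Hilbert space theory of the type II vertex operators.

The second is to identify the vertex operator states with the limit of the ground states of finite rings, for which the integrals of [8] were derived.

Our proof does not use the bosonization of [5]. It would be interesting to use that bosonization to compute the constant in (1.1).
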